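\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vb}{\mathbf{v}}
\newcommand{\II}{\mathrm{II}}
\allowdisplaybreaks

\begin{document}

\title{Penrose Inequalities for Manifolds with Kaluza--Klein Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Penrose inequality for manifolds of nonnegative scalar curvature and dimension at most 7 that are asymptotic to $\R^d\times T$, where $T$ is a flat torus and $d\geq 3$. Apart from a topological condition on the fiber, as in the positive mass theorem, nothing is assumed about symmetry, spin structure, or the number of horizon components. The least mass compatible with a given horizon area is determined up to a dimensional factor, for every area and every torus. For a circle fiber it passes from the power law of a localized black hole to that of a black string when the horizon reaches the size of the circle. For horizons that are small compared to the torus we also obtain the asymptotically sharp constant.
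\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The Riemannian Penrose inequality bounds the mass of an asymptotically Euclidean (AE) manifold of nonnegative scalar curvature from below by the area of its horizon. It is due to Huisken--Ilmanen \cite{HI} and Bray \cite{Bray} in dimension 3, to Bray--Lee \cite{BrayLee} up to dimension 7, and has recently been treated in all dimensions by Bi--Zhu \cite{BiZhu}. In Kaluza--Klein theory, and in the study of gravitational instantons, the Euclidean end is replaced by one with a compact fiber. Positive mass theorems for such ends were found by Dai \cite{Dai}, Minerbe \cite{Minerbe}, Liu--Shi--Zhu \cite{LSZ}, Chen--Liu--Shi--Zhu \cite{CLSZ}, and Khuri--Wang \cite{KW}. In the presence of symmetry there are also lower bounds in terms of the degree of the end \cite{KW}, and in terms of a comparison instanton by Alaee--Khuri--Kunduri \cite{AKK}. None of these involves a horizon. We know of no earlier general lower bound for the mass in terms of horizon area that does not assume symmetry.

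Symmetry is a serious restriction in this problem. For metrics on which the circle fiber acts freely by isometries, the AE inequality applied to a conformal metric on the quotient shows that the uniform black string has the least mass. However, thin black strings are unstable, as discovered by Gregory--Laflamme \cite{GL}, and the black string inequality fails even for nearby data; see Figueras--Murata--Reall \cite{FMR}. A general inequality must therefore account for black holes of different effective dimensions, and cannot be a single power law.

\begin{definition}\label{AF}
Let $d\geq3$, let $T$ be a flat torus of dimension $n-d\geq 0$, and let $g_0$ be the product metric on $Y=\R^d\times T$. A complete, connected, oriented Riemannian manifold $(M^n,g)$ with compact boundary is \textit{asymptotically flat (AF) with fiber $T$} if the complement of a compact set is diffeomorphic to $(\R^d\setminus B_1)\times T$, if $R_g\in L^1(M)$, and if in Euclidean coordinates
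\begin{equation}
|\partial^l(g-g_0)|=O(r^{-q-l}),\qquad l=0,1,2,
\end{equation}
for some $q>(d-2)/2$. Here $r$ is the radial function of $\R^d$. We say that $M$ \textit{retracts onto its fiber} if the projection of the end to $T$ extends to a continuous map $M\to T$.
\end{definition}

The \textit{total mass} is the limit over coordinate cylinders
\begin{equation}
E=\lim_{r\to\infty}\int_{S^{d-1}_r\times T}(\partial_jg_{ij}-\partial_ig_{jj})\nu^i .
\end{equation}
The boundary will be called \textit{trapped} if it is nonempty and its mean curvature, with respect to the normal pointing into $M$, satisfies $H\leq 0$. The \textit{horizon area} $A$ is the infimum of the $(n-1)$-volumes of closed hypersurfaces that separate $\partial M$ from infinity. For an outermost minimal boundary $A=|\partial M|$.

Let $\vb(s)$ be the volume of a ball of radius $s$ in $Y$. The functions $\vb(s)/s$ and $\vb(s)/s^2$ increase from $0$ to $\infty$, so we may define an increasing function $\Psi$ by
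\begin{equation}\label{Psi}
\Psi\left(\frac{\vb(s)}{s}\right)=\frac{\vb(s)}{s^2},\qquad \Psi(0)=0 .
\end{equation}
Up to a constant, $\Psi(A)$ is the capacity of a ball in $Y$ with boundary area $A$.

\begin{theorem}\label{A}
Let $(M^n,g)$, $n\leq7$, be an AF manifold with nonnegative scalar curvature and trapped boundary, which retracts onto its fiber $T$. Then
\begin{equation}
E\geq c_n\Psi(A),
\end{equation}
where $c_n>0$ depends only on $n$, and in particular not on $T$.
\end{theorem}

When $T$ is a circle of length $2\pi\ell$ we have $E=2\pi\ell\omega_{n-2}m$, where $m$ is the mass of \cite{KW} and $\omega_j=|S^j|$. Moreover $\vb(s)$ is comparable to $\min\{s^n,\ell s^{n-1}\}$. By Lefschetz duality, $M$ retracts onto its fiber exactly when a coordinate sphere $S^{n-2}_r\times\{\theta\}$ is trivial in $H_{n-2}(M,\partial M;\mathbb{Z})$. This is the hypothesis of the positive mass theorem \cite[Theorem 1.2]{KW}, taken relative to the boundary. Some such hypothesis is needed, because the Euclidean Reissner--Nordstr\"om metrics can have negative mass.

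\begin{corollary}\label{cor}
Let $(M^n,g)$, $4\leq n\leq 7$, be AF with a circle fiber of length $2\pi\ell$, nonnegative scalar curvature, and trapped boundary. If a coordinate sphere is trivial in $H_{n-2}(M,\partial M;\mathbb{Z})$, then
\begin{equation}
m\geq c_n\min\left\{\frac{1}{\ell}A^{\frac{n-2}{n-1}},\ \Big(\frac{A}{\ell}\Big)^{\frac{n-3}{n-2}}\right\}.
\end{equation}
\end{corollary}

The two entries are the scaling laws of the $n$-dimensional Schwarzschild manifold and of the black string. They cross at $A=\ell^{n-1}$, the scale of the Gregory--Laflamme transition. In the first regime we can identify the constant. Let $\iota$ denote the injectivity radius of $Y$.

\begin{theorem}\label{B}
For every $\epsilon>0$ there is $\kappa=\kappa(n,\epsilon)>0$ with the following property. If $(M^n,g)$ is as in Theorem \ref{A} and $A\leq\kappa\,\iota^{n-1}$, then
\begin{equation}
E\geq(1-\epsilon)(n-1)\,\omega_{n-1}^{\frac1{n-1}}A^{\frac{n-2}{n-1}} .
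\end{equation}
\end{theorem}

Only the area is assumed to be small. The horizon may wrap around the torus or have many distant components, and no bound on the curvature is imposed. If $T$ is a point then $\iota=\infty$, and Theorem \ref{B} reduces to the Riemannian Penrose inequality, which is not used in the proof. The next result shows that neither theorem can be improved in form.

\begin{theorem}\label{C}
Let $\mathcal{E}_T(A)$ be the infimum of the total mass over all manifolds as in Theorem \ref{A} with horizon area at least $A$. Then $c_n\Psi(A)\leq\mathcal{E}_T(A)\leq C_n\Psi(A)$ for all $T$ and all $A>0$. Furthermore
\begin{equation}
\mathcal{E}_T(A)=(1+o(1))(n-1)\,\omega_{n-1}^{\frac1{n-1}}A^{\frac{n-2}{n-1}}\qquad\text{as }A/\iota^{n-1}\to0 .
\end{equation}
\end{theorem}

\begin{remark}
The restriction $n\leq7$ enters only through Lemma \ref{geroch}, and may be removed by appealing to \cite{SY3} there. We do not determine the sharp constant for large horizons, where one expects the uniform black string to be optimal, and we do not treat ends that are nontrivial bundles.
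\end{remark}

The proof of Theorem \ref{A} uses minimal graphs to build a map $M\to Y$ whose Hessian is controlled by the mass. Such coordinates were introduced in the AE setting by Wang--Zhang \cite{WZ}, and we construct them here for ends with a fiber and in the presence of a boundary. The passage from a Hessian bound to an area bound follows the method of Dong--Song \cite{DS}, which Allen--Bryden--Kazaras--Khuri \cite{ABKK} used to prove a Penrose inequality with suboptimal constant in dimension 3. This method cannot give a sharp constant. For Theorem \ref{B} we stretch the metric across the leaves of weak inverse mean curvature flow and apply the positive mass theorem to the result. This bounds the total mean curvature of the leaves at an intermediate scale, where the minimal graph coordinates supply a nearly Euclidean isoperimetric inequality. Changing the lapse of a foliation goes back to Bartnik \cite{Bartnik}, and the infinitesimal form of our identity is related to the monotonicity formula of Brendle--Hung--Wang \cite{BHW}.

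The paper is arranged as follows. Section \ref{sec2} contains a localized form of the positive mass theorem. Minimal graph coordinates are constructed in Section \ref{sec3}, and Theorem \ref{A} is proved in Section \ref{sec4}. The deformation along inverse mean curvature flow is studied in Section \ref{sec5}, and is applied to prove Theorem \ref{B} in Section \ref{sec6}. The examples needed for Theorem \ref{C} are given in Section \ref{sec7}.

\section{A Localized Positive Mass Theorem}\label{sec2}

In this section we put the positive mass theorem into the form in which it will be applied. Until Section \ref{sec7}, $(M,g)$ satisfies the hypotheses of Theorem \ref{A}. We set
\[
\gamma=\frac{n-2}{n-1},\qquad M_R=M\setminus\{r>R\},
\]
and assume, as we may, that $q\leq(d-1)/2$. Constants $c_n,C_n$ depend only on $n$. Terms $o(1)$ refer to the limit $R\to\infty$ with $(M,g)$ fixed. Mean curvatures of $\partial M$ are always taken with respect to the inward unit normal $\nu$.

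\subsection{Compactification}
For a metric $k$ and a function $f$, consider the measure and weighted scalar curvature
\[
d\mu=e^{-f}dV_k,\qquad S=R_k+2\Delta_kf-|\nabla f|_k^2 .
\]
Put $\sigma=4$ in general. When $f\equiv0$, the results of this section also hold with $\sigma=4/\gamma$. For large $R$, let $N_R$ be the compact manifold with boundary $\partial M$ obtained by cutting off the end along the boundary of $[-3R,3R]^d\times T$ and identifying opposite faces.

\begin{lemma}\label{geroch}
If $(k,f)$ is defined on $N_R$ and $H_k-\nu(f)\leq0$ on the boundary, then there is a smooth $\phi>0$ with $\int_{N_R}(\sigma|\nabla\phi|_k^2+S\phi^2)\,d\mu\leq0$.
\end{lemma}

\begin{proof}
The double of $N_R$ has a degree one map to $(\R^d/6R\mathbb{Z}^d)\times T$. Its first component is the $\R^d$-coordinate, cut off to zero inside $\{r\leq R\}$ and extended by zero to the second copy. Its second component is the retraction, on both copies. By Schoen--Yau \cite{SY1}, the double carries no metric of positive scalar curvature. Let $\psi>0$ be the first eigenfunction of the quadratic form
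\begin{equation}\label{yamabe}
\int_{N_R}\Big(\frac4\gamma|\nabla\psi|_k^2+R_k\psi^2\Big)dV_k-2\int_{\partial M}H_k\psi^2 .
\end{equation}
If the eigenvalue were positive, $\psi^{4/(n-2)}k$ would have positive scalar curvature and minimal boundary. A small conformal perturbation would make the boundary strictly mean convex, and the doubling theorem of Gromov--Lawson \cite{GrL} would give a contradiction. Hence \eqref{yamabe} is nonpositive, which settles the case $f\equiv0$. In general, lower $4/\gamma$ to $4$ and write $\psi=e^{-f/2}\phi$. After an integration by parts the form becomes
\[
\int_{N_R}(4|\nabla\phi|_k^2+S\phi^2)\,d\mu-2\int_{\partial M}(H_k-\nu(f))\psi^2 . \qedhere
\]
\end{proof}

\subsection{The localized inequality}
In the end write $d\mu=\mu\,dx$. The second order part of $S$ is $-\partial_i\partial_jk^{ij}-2k^{ij}\partial_i\partial_j\log\mu$. Therefore
\begin{equation}\label{divform}
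S\mu=\partial_iU^i+O(|\partial k|^2+|\partial f|^2),\qquad U^i=-\mu\,\partial_jk^{ij}-2k^{ij}\partial_j\mu ,
\end{equation}
wherever $k$, $k^{-1}$ and $f$ are bounded. For $(k,f)=(g,0)$, the flux of $U$ through $\{r=R\}$ tends to $E$.

\begin{proposition}\label{local}
Let $k_0$, $f_0$ be constant, with $g_0\leq k_0\leq2g_0$ and $e^{-f_0}dV_{k_0}=dx$. Suppose that for each large $R$ a pair $(k,f)$ is given on $M_{2R}$ with the following properties.
\begin{itemize}
\item[(i)] $H_k-\nu(f)\leq0$ on $\partial M$, and $S\geq0$ for $R/2\leq r\leq R$.
\item[(ii)] For $R/2\leq r\leq2R$, the differences $k-k_0$ and $f-f_0$ are $O(R^{-q})$ and their first derivatives are $O(R^{-1-q})$.
\item[(iii)] The flux of $U$ through $\{r=\rho\}$ is $E+o(1)$, uniformly for $R/2\leq\rho\leq R$.
\end{itemize}
Then there is a smooth function $\phi$ on $M_R$, equal to $1$ on $\{r=R\}$, such that
\begin{equation}\label{localineq}
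\int_{M_{R/2}}(\sigma|\nabla\phi|_k^2+S\phi^2)\,d\mu+c_n\int_{M_R\setminus M_{R/2}}|\nabla\phi|_g^2\,dV_g\leq E+o(1).
\end{equation}
The error term depends only on the data in $\{r\geq R/2\}$.
\end{proposition}

\begin{proof}
Interpolate between $(k,f)$ and $(k_0,f_0)$ on $\{R\leq r\leq 2R\}$. This gives a pair on $N_R$ for which the estimates in (ii) hold on $D=N_R\setminus M_{R/2}$. Take $\phi$ from Lemma \ref{geroch}, normalized to have mean value $1$ on $D$, and put $\mathcal{D}=\int_D|\partial\phi|^2dx$. Once $R$ exceeds the diameter of $T$, the Poincar\'e inequality reads
\begin{equation}\label{poinc}
\int_D(\phi-1)^2dx\leq C_nR^2\mathcal{D}.
\end{equation}
Let $0\le\chi(r)\le1$ vanish for $r\leq R/2$ and equal $1$ for $r\geq R$, with $|\chi'|\leq4/R$. By (iii) we have $\int U^i\partial_i\chi\,dx=E+o(1)$. Since $U=O(R^{-1-q})$ on $D$, integrating \eqref{divform} by parts gives
\[
\Big|\int_D\chi S\phi^2d\mu+E\Big|\leq o(1)+C\int_D\big(R^{-2-q}|\phi^2-1|+R^{-1-q}\phi|\partial\phi|+R^{-2-2q}\phi^2\big)dx .
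\]
The right side is $o(1)(1+\mathcal{D})$, by \eqref{poinc}, the Cauchy--Schwarz inequality, and the facts that $|D|=O(R^d)$ and $2q>d-2$. Moreover $(1-\chi)S\geq0$ on $D$, and $\sigma\int_D|\nabla\phi|_k^2d\mu\geq(2-o(1))\mathcal{D}$. Hence
\[
\int_{M_{R/2}}(\sigma|\nabla\phi|_k^2+S\phi^2)\,d\mu+\mathcal{D}\leq E+o(1).
\]
Replacing $\phi$ by $(1-\chi)\phi+\chi$ and using \eqref{poinc} again yields \eqref{localineq}.
\end{proof}

\section{Minimal Graph Coordinates}\label{sec3}

The aim of this section is to construct a map to $Y$ whose distortion has Dirichlet energy controlled by the mass. Using the retraction, fix a smooth map $x:M\to Y$ that agrees with the asymptotic chart for large $r$ and is constant along normal geodesics near $\partial M$. Its Euclidean components $x^\alpha$ are locally defined up to constants, so each $dx^\alpha$ is a global closed 1-form.

\subsection{Existence of the graphs}
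Fix an index $\alpha$ and put $\lambda=1/10$. For $u=\lambda x^\alpha+w$, with $w$ single valued, write
\[
W=\sqrt{1+|\nabla u|^2},\qquad X=\frac{\nabla u}{W},\qquad \bar g=g+du^2,\qquad \bar g^{-1}=g^{-1}-X\otimes X .
\]
The minimal surface equation is $\dv X=0$, or equivalently $\bar g^{ij}\nabla_{ij}u=0$. Let $\mathbf{A}$ and $\mathbf{n}$ be the second fundamental form and unit normal of a minimal graph in $M\times\R$. Its Laplacian is $\bar\Delta=\bar g^{ij}\nabla_{ij}$, and the Jacobi equation for $W^{-1}$ is
\begin{equation}\label{jacobi}
\bar\Delta\log W=|\mathbf{A}|^2+\Ric(\mathbf{n},\mathbf{n})+|\nabla\log W|_{\bar g}^2 .
\end{equation}

\begin{lemma}\label{graph}
For large $R$ there is a smooth solution of $\dv X=0$ on $M_{4R}$, with $\nu(w)=0$ on $\partial M$ and $w=0$ on $\{r=4R\}$. It satisfies
\begin{equation}\label{decay}
|\nabla w|+R|\nabla^2w|=O(R^{-q})\qquad\text{for }R/2\leq r\leq2R .
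\end{equation}
\end{lemma}

\begin{proof}
We use the continuity method in $\lambda\in[0,1/10]$. The linearized problem is invertible, so by standard theory \cite{LU} existence follows from an a priori $C^1$ bound. This bound may depend on $R$.

Testing the equation with $(w-\tau)_+$, $\tau\ge0$, gives $\int_{\{w>\tau\}}X\cdot\nabla w=0$. Since $X\cdot\nabla w\geq|\nabla w|-C$, the $L^1$ Sobolev inequality yields
\[
(\tau'-\tau)\,|\{w>\tau'\}|^{\frac{n-1}{n}}\leq C\,|\{w>\tau\}|\qquad\text{for }\tau'>\tau .
\]
Stampacchia's iteration bounds $w$ from above, and a lower bound is obtained in the same way.

Next we construct a barrier of the type used in \cite{SY2}. For $\Lambda\leq r\leq4R$ let
\[
\beta(r)=\int_r^{4R}\xi(\rho)\,d\rho,\qquad \xi(\rho)=\big((\rho/\Lambda)^{2q}-1\big)^{-1/2},\qquad\text{so that }\beta''=\frac{q\,\xi(1+\xi^2)}{r}.
\]
Compute $W$ and $\bar g$ for the function $u_+=\lambda x^\alpha+\beta$. Up to relative errors $O(\Lambda^{-q})$, the part of $\nabla u_+$ tangent to the level sets of $r$ has length at most $\lambda$, and $W^2\geq(1-\lambda)(1+\xi^2)$. Thus, up to such errors,
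\[
\bar g^{ij}r_ir_j\leq\frac{1+\lambda^2}{(1-\lambda)(1+\xi^2)},\qquad \bar g^{ij}\nabla_{ij}r\geq\frac{d-1-\lambda^2}{r}.
\]
In addition $\nabla^2x^\alpha=O(r^{-1-q})$ and $\xi\geq(\Lambda/r)^q$. It follows that
\[
\bar g^{ij}\nabla_{ij}u_+\leq\frac{\xi}{r}\Big(q\,\frac{1+\lambda^2}{1-\lambda}-(d-1)+\lambda^2+O(\Lambda^{-q})\Big)<0
\]
for a large $\Lambda$ independent of $R$, because $q\leq(d-1)/2$. Hence $w-\beta$ has no interior maximum. It has no maximum on $\{r=\Lambda\}$ either, as $\beta'=-\infty$ there. Applying the same reasoning to $-u$, we find $|w|\leq\beta$ for $\Lambda\leq r\leq4R$. In particular $\nabla w$ is bounded on the outer boundary.

Differentiating $\nu(u)=0$ along $\nabla u$ shows that on $\partial M$
\begin{equation}\label{bdry}
\nu(\log W)=-\langle\nabla_X\nu,X\rangle .
\end{equation}
This is bounded, so there is a fixed smooth function $\zeta$ such that $\log W+Kw+\zeta$ has no maximum on $\partial M$, for any constant $K>0$. Note that $\bar\Delta w=-\lambda\bar g^{ij}\nabla_{ij}x^\alpha$ is bounded. At an interior maximum, \eqref{jacobi} therefore gives $|K\,dw+d\zeta|_{\bar g}^2\leq C(1+K)$, and so $|dw|_{\bar g}\leq1/2$ if $K$ is large. But $|dw|_{\bar g}\geq\bar g^{-1}(dw,du)\geq1-C/W$. Thus $W$ is bounded at the maximum, and hence everywhere. This proves existence.

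To obtain \eqref{decay}, lift $\{R/4\leq r\leq4R\}$ to $\R^d\times\R^{n-d}$, and rescale lengths and $u$ by $R^{-1}$. The metric is then $O(R^{-q})$ close to Euclidean in $C^2$, and the barrier shows that the rescaled $w$ is $O(R^{-q})$. The interior gradient estimate \cite{Spruck} and the H\"older estimate for the gradient \cite{LU} show that $\bar g^{ij}$ is uniformly elliptic and H\"older continuous on smaller annuli. Schauder estimates for $\bar g^{ij}\nabla_{ij}w=-\lambda\bar g^{ij}\nabla_{ij}x^\alpha$ now give the result.
\end{proof}

\subsection{The distortion function}

\begin{proposition}\label{coords}
For large $R$ there are a smooth map $\Phi:M_R\to Y$ and a function $Q\geq0$, with $Q^2$ smooth, such that:
\begin{itemize}
\item[(i)] the eigenvalues of $\Phi^*g_0$ with respect to $g$ lie in $[1-Q,1+Q]$;
\item[(ii)] $Q\geq1$ on $\partial M$, and $Q=o(1)$ on $\{r=R\}$;
\item[(iii)] $\int_{\{Q\leq1/2\}}|\nabla Q|^2\,dV_g\leq C_nE+o(1)$.
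\end{itemize}
\end{proposition}

\begin{proof}
Let $u$ be given by Lemma \ref{graph}. We apply Proposition \ref{local} with $k=\bar g$, $f=\log W$ and $k_0=g_0+\lambda^2(dx^\alpha)^2$, so that $d\mu=dV_g$. The Gauss equation $R_{\bar g}=R_g-2\Ric(\mathbf{n},\mathbf{n})-|\mathbf{A}|^2$ and \eqref{jacobi} give the Schoen--Yau identity \cite{SY2} in the form
\[
S=R_g+|\mathbf{A}|^2+|\nabla\log W|_{\bar g}^2\geq|\mathbf{A}|^2 .
\]
The graph meets $\partial M\times\R$ orthogonally, so $H_{\bar g}=H_g-\langle\nabla_X\nu,X\rangle$. By \eqref{bdry}, $H_{\bar g}-\nu(f)=H_g\leq0$. This verifies hypothesis (i), and hypothesis (ii) follows from \eqref{decay}.

For the flux, let $Z=\mu X$, so that $\partial_jZ^j=0$. Let $X_0$ be the constant value of $X$ in the flat model, and let $U_g$ be the field \eqref{divform} of $(g,0)$. Then
\[
U^i-U_g^i=X^j\partial_jZ^i+X^i\partial_jZ^j=\partial_j\big(X_0^jZ^i-X_0^iZ^j\big)+O(R^{-1-2q}).
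\]
The divergence of an antisymmetric tensor has zero flux through closed hypersurfaces, so hypothesis (iii) holds as well.

We obtain functions $u_\alpha=\lambda x^\alpha+w_\alpha$ and $\phi_\alpha$ for $\alpha=1,\dots,n$. Note that \eqref{localineq} implies $E\geq0$. Define
\[
\Phi=x+\lambda^{-1}(w_1,\dots,w_n),\qquad
Q^2=\sum_{\alpha,\alpha'}\big(\lambda^{-2}\langle\nabla u_\alpha,\nabla u_{\alpha'}\rangle-\delta_{\alpha\alpha'}\big)^2+\sum_\alpha(\phi_\alpha-1)^2 .
\]
Conclusion (i) is immediate. On $\partial M$ we have $d\Phi(\nu)=0$, which forces $Q\geq1$, and \eqref{decay} gives the rest of (ii). On $\{Q\leq1/2\}$ we have $\phi_\alpha\geq1/2$ and $W_\alpha\leq2$. Hence on this set
\[
|\nabla Q|^2\leq C_n\sum_\alpha\big(|\nabla\phi_\alpha|_g^2+|\nabla^2u_\alpha|_g^2\big)\leq C_n\sum_\alpha\big(|\nabla\phi_\alpha|_{\bar g_\alpha}^2+|\mathbf{A}_\alpha|^2\phi_\alpha^2\big).
\]
The integral of $|\nabla^2u_\alpha|^2$ over $M_R\setminus M_{R/2}$ is $O(R^{d-2-2q})=o(1)$. Conclusion (iii) now follows from \eqref{localineq}.
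\end{proof}

\section{Mass Lower Bounds in Terms of Horizon Area}\label{sec4}

Here we transfer the isoperimetric inequality of $Y$ to the region where $Q$ is small, and deduce Theorem \ref{A}. The map $\Phi$ need not be injective there.

\subsection{Isoperimetric inequalities}
The ratio $\vb(s)/s^n$ is nonincreasing by Bishop--Gromov comparison. Since $\vb(s)$ is a multiple of $\int_T(s^2-\operatorname{dist}(0,y)^2)_+^{d/2}dy$, the ratio $\vb(s)/s^3$ is nondecreasing. Define $I$ by $I(\vb(s))=\vb(s)/s$. Then $I(V)/V^{2/3}$ is nondecreasing and $I(V)/V$ is decreasing.

\begin{lemma}\label{iso}
Let $0<\delta\leq1/2$. Let $\Omega\subset\{Q\leq\delta\}$ be a set of volume $V$ and finite perimeter $P$, compactly contained in the interior of $M_R$. Then $P\geq c_nI(V)$. If in addition $P/\iota^{n-1}$ is sufficiently small in terms of $n$ and $\delta$, then
\begin{equation}\label{sharpiso}
V\leq(1+C_n\delta)\,n^{-1}\omega_{n-1}^{-\frac1{n-1}}P^{\frac n{n-1}} .
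\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal{N}(y)$ be the number of preimages in $\Omega$ of $y\in Y$, and set $V_1=\int_Y\mathcal{N}$. Since $\Phi$ is a local diffeomorphism near $\overline\Omega$, the area formula and Stokes' theorem give
\[
V_1\geq(1-\delta)^{n/2}V,\qquad P_1:=\int_Y|D\mathcal{N}|\leq(1+\delta)^{(n-1)/2}P .
\]
We follow Coulhon--Saloff-Coste \cite{CS}. Choose $s$ with $\vb(s)=2V_1$, and let $\mathcal{N}_s$ be the average of $\mathcal{N}$ over balls of radius $s$. Then $\mathcal{N}_s\leq1/2$. As $\mathcal{N}$ is integer valued,
\[
\tfrac12V_1\leq\|\mathcal{N}-\mathcal{N}_s\|_{L^1}\leq sP_1 .
\]
Thus $P_1\geq I(2V_1)/4$, which proves the first claim.

Now take $\chi\geq0$ supported in a ball of radius less than $\iota$, with $\int\chi=1$ and $\int|\nabla\chi|\leq C_n/\iota$. Apply the sharp Euclidean Sobolev inequality to $\mathcal{N}\chi(\cdot-y)$ and integrate over $y$. This yields
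\[
V_1^{\frac{n-1}n}\leq\|\mathcal{N}\|_{L^{n/(n-1)}}\leq\Big(n\,\omega_{n-1}^{\frac1{n-1}}\Big)^{-\frac{n-1}n}P_1+C_n\frac{V_1}{\iota}.
\]
If $P/\iota^{n-1}$ is small, then so is $V_1/\iota^n$ by the first part, and the last term can be absorbed.
\end{proof}

\begin{lemma}\label{level}
Let $h\geq Q$ be a function on $M_R$ with $h^2$ smooth, and let $0<\delta\leq1/2$. Assume that $h<\delta/2$ on $\{r=R\}$. Let $P_0$ be the infimum of $|\{h=\tau\}|$ over regular values $\tau\in(\delta/2,\delta)$. Then $P_0\geq A$ and
\[
\Psi(P_0)\leq C_n\delta^{-2}\int_{\{\delta/2\leq h\leq\delta\}}|\nabla h|^2 .
\]
\end{lemma}

\begin{proof}
Since $h\geq1$ on $\partial M$, each of these level sets separates $\partial M$ from infinity. Hence $P_0\geq A>0$. For $0<\tau<\delta/4$, let $V(\tau)$ and $P(\tau)$ be the volume and perimeter of $\Omega_\tau=\{|h-3\delta/4|\leq\tau\}$, and let $e(\tau)=\int_{\Omega_\tau}|\nabla h|^2$. For almost every $\tau$, the coarea formula and Lemma \ref{iso} give
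\[
V'e'\geq P^2\geq c_n\max\{P_0,I(V)\}^2 .
\]
Both $V$ and $e$ are monotone, so the Cauchy--Schwarz inequality yields
\[
\frac{\delta^2}{16}\leq\Big(\int_0^{\delta/4}e'\,d\tau\Big)\Big(\int_0^{\delta/4}\frac{V'}{P^2}\,d\tau\Big)\leq C_n\,e(\delta/4)\int_0^\infty\frac{dV}{\max\{P_0,I(V)\}^2}.
\]
Write $P_0=\vb(s)/s$. Then $I(V)\geq P_0(V/\vb(s))^{2/3}$ for $V\geq\vb(s)$. The last integral is therefore at most $4\vb(s)/P_0^2=4/\Psi(P_0)$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Apply Lemma \ref{level} with $h=Q$ and $\delta=1/2$. By Proposition \ref{coords} we obtain $\Psi(A)\leq C_nE+o(1)$, and the theorem follows on letting $R\to\infty$. \qed

\section{A Deformation Along Inverse Mean Curvature Flow}\label{sec5}

In this section the mass is shown to dominate an averaged total mean curvature of the leaves of inverse mean curvature flow. Unless indicated otherwise, integrals and norms are taken with respect to $g$.

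\subsection{The weak flow}
We recall what is needed from Huisken--Ilmanen \cite[Property 1.4, Lemma 1.6, and Theorem 3.1 with its proof]{HI}. These results hold in every dimension, and require only a proper subsolution near infinity; here $\log r$ is one. To place ourselves in their setting we fill in $\partial M$, which is cobordant to $S^{d-1}\times T$, with any compact manifold.

There is a proper, locally Lipschitz function $t\geq0$ on $M$ with the following properties. For $\tau>0$ let $\Sigma_\tau$ be the reduced boundary of $\{t<\tau\}$ in the interior of $M$.
\begin{itemize}
\item[(a)] Each $\Sigma_\tau$ is outer-minimizing, and $|\Sigma_\tau|=Ae^\tau$.
\item[(b)] Along a sequence $\varepsilon\to0$, the function $t$ is the locally uniform limit of smooth functions $t_\varepsilon$, defined on domains exhausting $M$, with locally uniformly bounded gradients and
\begin{equation}\label{reg}
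\dv\frac{\nabla t_\varepsilon}{\sqrt{\varepsilon^2+|\nabla t_\varepsilon|^2}}=\sqrt{\varepsilon^2+|\nabla t_\varepsilon|^2},\qquad t_\varepsilon=0\ \text{ on }\partial M .
\end{equation}
\end{itemize}
The constant in (a) is identified as follows. By \cite{HI} we have $|\Sigma_\tau|=A_*e^\tau$ for some $A_*$, and clearly $A_*\geq A$. The minimizing property of the weak flow shows that every enclosing hypersurface $\Sigma$ satisfies $|\Sigma|\geq|\Sigma_\tau|-\int_{\{t<\tau\}}|\nabla t|=A_*$.

\begin{proposition}\label{imcf}
Let $0<\delta\leq1/2$ and $L\geq1$, with $e^{-\gamma L}\leq\delta$. For large $R$ there is a smooth function $\phi$ on $M_R$, equal to $1$ on $\{r=R\}$, such that
\begin{equation}\label{imcfineq}
c\int_{M_R}|\nabla\phi|^2+\frac{(1-\delta)^3}{L}\int_{\{L<t<2L\}}e^{-\gamma t}|\nabla t|^2\phi^2\leq E+o(1).
\end{equation}
Here $c>0$ depends only on $n$ and $\delta$.
\end{proposition}

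\subsection{The stretched metric}
Choose a smooth nonincreasing function $\eta$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[3L,\infty)$, with $|\eta'|\geq(1-\delta)/L$ on $[L,2L]$. Set
\begin{equation}\label{adef}
a(\tau)=(1-\delta)e^{-\gamma\tau}\eta(\tau),\qquad\text{so that}\qquad -(a'+\gamma a)=(1-\delta)e^{-\gamma\tau}|\eta'| .
\end{equation}
Fix $R$ with $\{t\leq3L+1\}\subset M_{R/4}$. Below, $C$ denotes constants that are independent of $\varepsilon$, and $a,a'$ are evaluated at $t_\varepsilon$. For small $\varepsilon$ we have $a\leq1-\delta/2$. We now write
\[
W=\sqrt{\varepsilon^2+|\nabla t_\varepsilon|^2},\quad X=\frac{\nabla t_\varepsilon}{W},\quad z=|X|,\quad b=az^2,\quad \Xi=(1-b)^{-1/2}.
\]
Define a smooth metric by $k^{-1}=g^{-1}-a\,X\otimes X$ on $M_{R/2}$, and by $k=g$ elsewhere.

The critical set of $t_\varepsilon$ has measure zero, since $\Delta t_\varepsilon=\varepsilon^2$ on it. Away from this set, let $e=X/z$ be the unit normal of the level sets, with second fundamental form $\II$ and mean curvature $H$. Let $\nabla^\top$ be the tangential gradient, and put $p=e(z)$. Then \eqref{reg} and the definitions give
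\begin{equation}\label{basic}
zH=W-p,\qquad e(b)=z(a'z^2W+2ap),\qquad W^2(1-z^2)=\varepsilon^2 .
\end{equation}

\begin{lemma}\label{stretch}
For every smooth function $\psi$,
\begin{equation}\label{stretchineq}
\begin{split}
\int_{M_{R/2}}\Big(\frac4\gamma|\nabla\psi|_k^2+R_k\psi^2\Big)dV_k\geq\int_{M_{R/2}}\Big[&\,2|\nabla^\top\psi|^2+\frac4\Xi\Big(e(\psi)-\frac\gamma2b\,\Xi^2H\psi\Big)^2\\
&-\Xi^3\big(\gamma bH^2+He(b)\big)\psi^2\Big].
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Locally $g=\varrho^2dt_\varepsilon^2+g^\top$ with lapse $\varrho=|\nabla t_\varepsilon|^{-1}$, and
\[
R_g=R_{g^\top}-2\varrho^{-1}\Delta_{g^\top}\varrho-|\II|^2-H^2-2e(H).
\]
The metric $k$ is obtained by replacing $\varrho$ with $\Xi\varrho$. Hence $dV_k=\Xi\,dV_g$, $|\nabla\psi|^2_k=|\nabla^\top\psi|^2+\Xi^{-2}e(\psi)^2$, and
\[
R_k=R_g-2\Xi^{-1}\Delta_{g^\top}\Xi-4\nabla^\top\log\Xi\cdot\nabla\log\varrho+b\big(|\II|^2+H^2+2e(H)\big)+He(b).
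\]
With $Z=2b\,\Xi He-2\nabla^\top\Xi$, this may be rewritten as
\begin{equation}\label{Rk}
\Xi R_k=\Xi R_g+\dv Z+2\nabla^\top\Xi\cdot\nabla\log|\nabla t_\varepsilon|+\Xi b\,(|\II|^2-H^2)-\Xi^3He(b).
\end{equation}
Multiply by $\psi^2$ and integrate by parts. For fixed $\varepsilon$, all terms in \eqref{Rk} are bounded, $z$ is Lipschitz, and $|Z|=O(z)$. A cutoff in $z$ then shows that the critical set contributes nothing. On $\partial M$ the outward component of $Z$ is $2b\,\Xi|H|\geq0$, because the boundary is trapped. So $\int\psi^2\dv Z\geq-2\int\psi\,Z\cdot\nabla\psi$.

The tangential terms in the resulting integrand are
\[
\Xi\Big(\frac4\gamma|\nabla^\top\psi|^2+4\psi\,\nabla^\top\psi\cdot\nabla\log\Xi+2\psi^2\,\nabla^\top\log\Xi\cdot\nabla\log|\nabla t_\varepsilon|\Big).
\]
Since $a$ is constant on level sets, $\nabla^\top\log\Xi=\frac{b(1-z^2)}{1-b}\nabla^\top\log|\nabla t_\varepsilon|$, and the coefficient lies in $[0,1]$. The last term in parentheses is thus at least $2\psi^2|\nabla^\top\log\Xi|^2$. Hence the whole expression is at least $2|\nabla^\top\psi|^2$.

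For the remaining terms we use $R_g\geq0$ and $|\II|^2-H^2\geq-\gamma H^2$. They are bounded below by
\[
\frac{4}{\gamma\Xi}\,e(\psi)^2-4b\,\Xi H\psi\,e(\psi)-\big(\gamma\,\Xi bH^2+\Xi^3He(b)\big)\psi^2 .
\]
Completing the square, with the help of $1+b\,\Xi^2=\Xi^2$, gives \eqref{stretchineq}.
\end{proof}

\subsection{Proof of Proposition \ref{imcf}}
By \eqref{basic}, the zeroth order coefficient in \eqref{stretchineq} is
\begin{equation}\label{potential}
-\Xi^3\big(\gamma bH^2+He(b)\big)=\Xi^3\big(-(a'+\gamma a)|\nabla t_\varepsilon|^2-\gamma a\varepsilon^2+(2-\gamma)ap^2\big)+pW\Theta ,
\end{equation}
where $\Theta(t_\varepsilon,z)=\Xi^3\big((2\gamma-2)a+a'z^2\big)$. We first show that the last term is negligible. Let
\[
\Gamma(\tau,z)=\int_0^z\frac{\Theta(\tau,y)}{\sqrt{1-y^2}}\,dy .
\]
Since $a$ is smooth and nonnegative, $|a'|\leq C\sqrt a$. Therefore $|\Gamma|\leq C\sqrt a\,z$ and $|\partial_\tau\Gamma|\leq C$. The vector field $\Gamma e$ is smooth, because $\Gamma$ is odd in $z$. As $W=\varepsilon(1-z^2)^{-1/2}$, we have
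\[
pW\Theta=\varepsilon\big(\dv(\Gamma e)-\Gamma H-\partial_\tau\Gamma\,|\nabla t_\varepsilon|\big),\qquad |\Gamma H|\leq C\sqrt a\,(W+|p|).
\]
Integration by parts and the trace inequality on $\partial M$ now give
\begin{equation}\label{error}
\Big|\int pW\Theta\,\psi^2\Big|\leq C\varepsilon\int_{M_{R/2}}\big(\psi^2+|\nabla\psi|^2+ap^2\psi^2\big).
\end{equation}

Next write $\psi=F(t_\varepsilon)\phi$, where $\log F(\tau)=-\int_\tau^\infty\frac{\gamma a}{2(1-a)}$, and the factor $F(t_\varepsilon)$ is extended by $1$ outside $M_{R/2}$. Comparison with the case $\eta\equiv1$ shows that
\begin{equation}\label{F}
1-(1-\delta)e^{-\gamma\tau}\leq F(\tau)^2\leq1 .
\end{equation}
From \eqref{basic} and $W(1-z^2)\leq\varepsilon$ we find
\[
\nabla^\top\psi=F\nabla^\top\phi,\qquad e(\psi)-\frac\gamma2b\,\Xi^2H\psi=Fe(\phi)+\frac\gamma2az\,\Xi^2p\,\psi+O(\varepsilon)\psi .
\]
Both $F^{-1}$ and $\Xi$ lie between $1$ and $\sqrt{2/\delta}$. Hence the two squares in \eqref{stretchineq}, together with the term containing $ap^2$ in \eqref{potential}, are at least
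\[
2c\,\big(|\nabla\phi|^2+ap^2\phi^2\big)-C\varepsilon^2\phi^2,\qquad c=c(n,\delta)>0 .
\]
For small $\varepsilon$ these terms absorb \eqref{error}, apart from a remainder $C\varepsilon\int\phi^2$.

We now apply Proposition \ref{local} to $k$, with $f\equiv0$, $k_0=g_0$ and $\sigma=4/\gamma$. Its hypotheses hold because $H_k=H_g/\Xi\leq0$ on $\partial M$ and $k=g$ for $r\geq R/2$. For the latter reason, its error term is independent of $\varepsilon$. Write the resulting test function as $F(t_\varepsilon)\phi_\varepsilon$. By \eqref{adef}, \eqref{F} and the estimates above, after decreasing $c$,
\[
2c\int_{M_R}|\nabla\phi_\varepsilon|^2+\frac{(1-\delta)^3}{L}\int_{\{L<t_\varepsilon<2L\}\cap M_R}e^{-\gamma t_\varepsilon}|\nabla t_\varepsilon|^2\phi_\varepsilon^2\leq E+o(1)+C\varepsilon\int_{M_R}\phi_\varepsilon^2 .
\]
Since $\phi_\varepsilon=1$ on $\{r=R\}$, the Poincar\'e inequality shows that $\phi_\varepsilon$ is bounded in $W^{1,2}(M_R)$ as $\varepsilon\to0$. A subsequence converges to some $\phi$, weakly in $W^{1,2}$ and strongly in $L^2$. By (b), $\phi_\varepsilon\nabla t_\varepsilon$ converges weakly in $L^2$ to $\phi\nabla t$. Lower semicontinuity gives \eqref{imcfineq}. Finally, as $\nabla t$ is bounded on $M_R$, we may replace $\phi$ by a smooth approximation with the same values on $\{r=R\}$. \qed

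\section{The Sharp Constant for Small Horizons}\label{sec6}

This section contains the proof of Theorem \ref{B}. Abbreviate $\mathbf{c}=(n-1)\omega_{n-1}^{1/(n-1)}$. We may assume that $E\leq\mathbf{c}A^\gamma$. We fix a small $\delta>0$, and then choose $L$ large, $\kappa$ small and $R$ large, in this order. The choices of $L$ and $\kappa$ will depend only on $n$ and $\delta$.

\subsection{Excision}
Take $Q$ from Proposition \ref{coords} and $\phi$ from Proposition \ref{imcf}, and set
\[
h=\sqrt{Q^2+(\phi-1)^2}.
\]
For large $R$, the integral of $|\nabla h|^2$ over $\{h\leq\delta\}$ is at most $C(n,\delta)A^\gamma$. Note that $\Psi(P)$ is a dimensional multiple of $P^\gamma$ when $P\leq c_n\iota^{n-1}$. If $\kappa$ is small, Lemma \ref{level} therefore provides a regular value $\tau_0\in(\delta/2,\delta)$ with
\[
|\{h=\tau_0\}|\leq C_*A,\qquad C_*=C_*(n,\delta).
\]
It is important that $C_*$ does not depend on $L$. We may thus choose $L$ so that $C_*e^{-L}$, $e^{-\gamma L}$ and $L^{-1}$ are all at most $\delta$.

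Let $\mathcal{G}=\{h<\tau_0\}$ and $\tau\in[L,2L]$. The complement $M_R\setminus\mathcal{G}$ is a compact region with outer boundary $\{h=\tau_0\}$. Adding it to $\{t<\tau\}$ cannot decrease perimeter, since $\Sigma_\tau$ is outer-minimizing. Hence $|\Sigma_\tau\setminus\mathcal{G}|\leq C_*A$ for almost every $\tau$, and so
\begin{equation}\label{arealow}
|\Sigma_\tau\cap\mathcal{G}|\geq(1-\delta)Ae^\tau .
\end{equation}
On the other hand, the set $\{t<\tau\}\cap\mathcal{G}$ has perimeter at most $(1+\delta)Ae^\tau$. If $\kappa e^{2L}$ is small enough, \eqref{sharpiso} bounds its volume by
\begin{equation}\label{volup}
V(\tau)\leq(1+C_n\delta)\,\frac{n-1}{n\,\mathbf{c}}\,(Ae^\tau)^{\frac n{n-1}} .
\end{equation}

\subsection{Proof of Theorem \ref{B}}
Let $\mathcal{G}_L=\mathcal{G}\cap\{L<t<2L\}$. The coarea formula and \eqref{arealow} give
\[
\int_{\mathcal{G}_L}e^{-t}|\nabla t|\geq(1-\delta)LA .
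\]
An integration by parts in $\tau$, together with \eqref{volup} and $L^{-1}\leq\delta$, gives
\[
\int_{\mathcal{G}_L}e^{-\frac{nt}{n-1}}\leq e^{-\frac{2nL}{n-1}}V(2L)+\frac n{n-1}\int_L^{2L}e^{-\frac{n\tau}{n-1}}V(\tau)\,d\tau\leq(1+C_n\delta)\frac{L}{\mathbf{c}}A^{\frac n{n-1}} .
\]
Since $\gamma+\frac n{n-1}=2$, the Cauchy--Schwarz inequality turns these two estimates into
\[
\frac1L\int_{\mathcal{G}_L}e^{-\gamma t}|\nabla t|^2\geq(1-C_n\delta)\,\mathbf{c}A^\gamma .
\]
We have $\phi\geq1-\delta$ on $\mathcal{G}$. Inserting this into \eqref{imcfineq} and letting $R\to\infty$ shows that $E\geq(1-C_n\delta)\mathbf{c}A^\gamma$. It remains to take $\delta$ with $C_n\delta\leq\epsilon$. \qed

\section{Optimality of the Bounds}\label{sec7}

We conclude by constructing the examples for Theorem \ref{C}. Fix $o\in Y$, let $\rho$ be the distance to $o$, and let $G$ be the Green's function, with $-\Delta G=\delta_o$ and $G\to0$ at infinity. The estimates of Li--Yau \cite{LY}, the growth properties of $\vb$, and the gradient estimate for positive harmonic functions on the universal cover give
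\begin{equation}\label{green}
c_n\frac{\rho^2}{\vb(\rho)}\leq G\leq C_n\frac{\rho^2}{\vb(\rho)},\qquad|\nabla G|\leq\frac{nG}{\rho}.
\end{equation}
For $s>0$ set $\theta=\vb(s)/s^2$ and $g_s=(1+\theta G)^{4/(n-2)}g_0$. This metric is scalar flat and AF, with total mass $E=4\theta/\gamma$. Sufficiently small spheres around $o$ are trapped. Removing the ball inside one of them produces a manifold as in Theorem \ref{A}, whose horizon area we denote by $A_s$.

\begin{proof}[Proof of Theorem \ref{C}]
The lower bounds follow from Theorems \ref{A} and \ref{B}. For the asymptotic statement, note that competitors with area above $\kappa\iota^{n-1}$ have $E\geq c_n\Psi(\kappa\iota^{n-1})$, which exceeds $\mathbf{c}A^\gamma$ once $A/\iota^{n-1}$ is small.

For the upper bounds, observe that $-\nabla G$ has unit flux through every enclosing hypersurface. Hence
\begin{equation}\label{calib}
A_s^{-1}\leq\sup\,|\nabla G|\,(1+\theta G)^{-2/\gamma}.
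\end{equation}
By \eqref{green} and $2/\gamma\geq2$, the function on the right is at most
\begin{equation}\label{twobounds}
C_n\min\Big\{\frac{\rho}{\vb(\rho)},\ \frac{\vb(\rho)}{\theta^2\rho^3}\Big\}\leq C_n\frac{s}{\vb(s)} .
\end{equation}
Here the first entry is used for $\rho\geq s$ and the second for $\rho\leq s$. Given $A$, choose $s$ with $\vb(s)/s=C_nA$, where $C_n\geq1$ is the constant in \eqref{twobounds}. Then $A_s\geq A$. Moreover $\theta=\Psi(C_nA)\leq C_n\Psi(A)$, since $\Psi(A)/A$ is decreasing. This proves the first upper bound.

Finally let $s/\iota\to0$, and fix a large number $K$. By \eqref{twobounds}, the region $\{\rho\geq Ks\}$ contributes at most $C_nK^{-2}s/\vb(s)$ to the supremum in \eqref{calib}. On $\{\rho\leq Ks\}$, the functions $G$ and $|\nabla G|$ agree with their Euclidean counterparts up to factors $1+o(1)$. Indeed, the difference of the two Green's functions is harmonic and $O(\iota^{2-n})$ on $\{\rho<\iota\}$. In the Euclidean case, the function in \eqref{calib} is the reciprocal of the area of the coordinate spheres in the Schwarzschild manifold of total mass $E$. Its supremum is thus $(\mathbf{c}/E)^{1/\gamma}$, a dimensional multiple of $s/\vb(s)$. It follows that $E\leq(1+o(1))\,\mathbf{c}A_s^\gamma$. Since $E$ takes every sufficiently small positive value as $s$ varies, this gives the second upper bound.
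\end{proof}

\end{document}
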